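\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{theoa}{Theorem}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theoa]{Remark}
\numberwithin{equation}{section}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\gl{\mathfrak l}\def\m{\mathfrak m}
\def\q{\mathfrak q}\def\gu{\mathfrak u}\def\n{\mathfrak n}\def\gj{\mathfrak j}
\def\gt{\mathfrak t}\def\z{\mathfrak z}\def\s{\mathfrak s}\def\gb{\mathfrak b}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}
\def\U{\mathcal U}\def\Z{\mathcal Z}\def\cS{\mathcal S}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\conv}{conv}\DeclareMathOperator{\hgt}{ht}
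\DeclareMathOperator{\SL}{SL}

\title{The Arthur type of restricted and induced representations of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unitary representations of real reductive groups whose Arthur $\SL(2)$ is principal in a Levi subgroup of the dual group. They include the tempered representations, the modules $A_\q(\lambda)$ in the weakly fair range, and everything unitarily induced from these. We prove that restriction to a reductive subgroup, induction from a reductive subgroup and tensor products turn such representations into direct integrals of representations of the same kind. A single $\SL(2)$ serves for the whole spectrum, and we give a formula for it. For these $\SL(2)$ this proves the real analogue of a conjecture of Clozel. The main tool is a translation principle for spectral measures.
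\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

For a real spherical space $Z$, the constant terms of Delorme, Kr\"otz and Souaifi \cite{DKS} lead to a description of $L^2(Z)$ by the twisted discrete series of the boundary degenerations \cite{DKKS}. This theory does not say which representations occur. Sakellaridis and Venkatesh \cite{SV} predict that they are of Arthur type, with one Arthur $\SL(2)$, principal in a Levi subgroup attached to $Z$.

Behind this prediction stands a wider principle, which Clozel \cite{Cl} extracted from Arthur's conjectures and the Burger--Sarnak method. Restriction, induction and tensor product should preserve Arthur type, and the $\SL(2)$ of the result should depend only on the $\SL(2)$ of the input. We prove this over $\R$, for all reductive groups and subgroups, whenever the input $\SL(2)$ is principal in a Levi subgroup. In type $A$ every $\SL(2)$ has this property.

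Here are the definitions. A real reductive group is the group of real points of a connected reductive group over $\R$. German letters denote complexified Lie algebras. For a standard Levi subalgebra $\gl\subset\g$, let $\rho_\gl$ be the half sum of its positive roots. Let $J_\gl=J_\gl^\g\subset\U(\g)$ be the common annihilator of the irreducible finite dimensional modules whose highest weight is orthogonal to the roots of $\gl$. Write $\theta$ for a Cartan involution and $\cL_\q$ for cohomological induction in the middle degree.

\begin{defi}
An irreducible unitary representation $\pi$ of $G$ is of \emph{type $\gl$} if, after conjugating $\gl$ in $\g$, there are a $\theta$-stable parabolic subalgebra $\q=\m+\gu$ with $\gl\subset\m$ and an irreducible unitary representation $\tau$ of $M=N_G(\q)$ such that:
\begin{enumerate}
\item[(a)] $\tau$ is annihilated by $J^\m_\gl$;
\item[(b)] $\tau$ has infinitesimal character $\rho_\gl+x+iy-\rho(\gu)$, where $x,y$ are real and orthogonal to the roots of $\gl$, and $x$ is rational, is fixed by $\theta$, and defines $\q$;
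\item[(c)] $\pi$ is a submodule of $\cL_\q(\tau)$.
\end{enumerate}
\end{defi}

Type $\gl$ means tempered if $\gl$ is a Cartan subalgebra, and one-dimensional if $\gl=\g$. The summands of a weakly fair $A_\q(\lambda)$ with Levi subalgebra $\gl$ are of type $\gl$, and unitary parabolic induction preserves the type. A representation may have more than one type.

For $y=0$, conditions (a) and (b) say that $\tau$ is special unipotent in the sense of \cite{BV}, up to a character, for the $\SL(2)$ which is principal in the Levi subgroup dual to $\gl$. By the Jordan decomposition of \cite{AIMV}, the members of Arthur packets with this $\SL(2)$ arise by induction from such representations. We use the above definition as the meaning of ``Arthur type'' and make no assertion about individual packets.

We treat the three operations together. Let $H\subset G$ and $G_1$ be real reductive groups, with an algebraic homomorphism $H\to G_1$. Let $P_1\subset G_{1,\C}$ be a parabolic subgroup with Levi subalgebra $\gl_1$, and put
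$$Y=G_\C\times^{H_\C}\big(G_{1,\C}/[P_1,P_1]\big).$$
Let $\gl\subset\g$ be the Levi subalgebra whose roots are those orthogonal to all highest weights of $G_\C$ in $\C[Y]$.

Let $\gt_\R$ be the real span of the cocharacters of a maximal torus of $H_\C$, with the norm given by an invariant form on $\g$. For $\gamma\in\gt_\R$ and a module $V$, let $r_V(\gamma)$ be half the sum of the positive eigenvalues of $\gamma$ on $V$. With $W_1$ the Weyl group of $\g_1$, set
$$c(\gamma)=2r_\h(\gamma)-r_\g(\gamma)-r_{\g_1}(\gamma)+\max_{w\in W_1}(w\rho_{\gl_1})(\gamma).$$

\begin{theoa}\label{main}
Let $\pi$ be a representation of $G_1$ of type $\gl_1$.
\begin{enumerate}
\item[(i)] In the direct integral decomposition of the unitary representation $\Ind_H^G(\pi|_H)$, almost every irreducible representation is of type $\gl$.
\item[(ii)] The function $2c(\gamma)-|\gamma|^2$ has a unique maximum point on the dominant chamber of $\gt_\R$, and this point is conjugate to $\rho_\gl$ under $G_\C$.
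\end{enumerate}
\end{theoa}

The subalgebra $\gl$ depends only on $\gl_1$ and the complex groups. It is independent of $\pi$ and of the real forms.

\begin{rema}
(a) \emph{Restriction} is the case $G=H\subset G_1$. Thus the restriction of a weakly fair $A_\q(\lambda)$ to any reductive subgroup has one type throughout its discrete and continuous spectrum.

(b) \emph{Induction} is the case $G_1=H$. It concerns square integrable sections of bundles over $G/H$, of finite or infinite rank. For the trivial line bundle, $\gl$ is the Levi subalgebra which appears in \cite{SV} and \cite{HO}.

(c) \emph{Tensor products} are the case $H=G$, $G_1=G\times G$. If the factors have types $\gl'$ and $\gl''$, and $+$ denotes the dominant conjugate, then $\rho_\gl^+$ is the point of the dominant chamber nearest to $\rho_{\gl'}^++\rho_{\gl''}^+-\rho_\g$.

(d) The conclusion is finer than a bound on matrix coefficients combined with a bound on annihilators. Let $\gl=\mathfrak{so}_2+\mathfrak{so}_{n-1}$. Every spherical complementary series of $\mathrm{SO}(n,1)$, with parameter $0<s<\frac{n-1}2$, is annihilated by $J_\gl$. It is of type $\gl$ only for $s\in\frac{n-1}2+\mathbb Z$.

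(e) We do not treat an $\SL(2)$ which is not principal in a Levi subgroup, nor non-reductive $H$, and we do not compute multiplicities.
\end{rema}

Clozel worked with unramified representations of $p$-adic groups. Venkatesh \cite{Ve} proved the principle for $p$-adic $\mathrm{GL}(n)$, for Levi subgroups and tensor products, using the classification of the unitary dual; see also \cite{LR}. Over $\R$, the discrete series of symmetric spaces were found by Oshima and Matsuki \cite{OM}. Benoist and Kobayashi \cite{BK1,BK4} determined when $L^2(G/H)$ is tempered, and $c$ is a variant of the function in their criterion. Harris and Oshima \cite{HO} identified the representations in $L^2(G/H)$ whose infinitesimal character is far from the walls, and asked about the others. Restrictions of $A_\q(\lambda)$ were studied by Kobayashi \cite{Ko} and Y.~Oshima \cite{Os} under hypotheses of discrete decomposability. Theorem \ref{main} needs no assumption of regularity, discreteness or sphericity.

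The proof moves the spectrum away from the origin. A representation in the spectrum has infinitesimal character $\rho_\gl+x+iy$. We replace $x$ by $(N+1)x$, and scale the parameter of $\pi$ at the same time. Theorem \ref{shift} provides a differential operator which does this without killing a given eigenfunction. Proposition \ref{contour} shows that the result is again unitary. For large $N$ it is then cohomologically induced, and we translate back.

Several ideas are borrowed. Translation along the ray through the infinitesimal character was used for the discrete series of a group in \cite{KKOS}. The length argument of Lemma \ref{down} is Vogan's \cite{V84}. So is the homology argument of Lemma \ref{vogan} \cite{V81}, which Penkov and Zuckerman \cite{PZ} extended to non-symmetric subalgebras. The use of a shortest asymptotic weight comes from the theory of instability, and the zonotope in Lemma \ref{koszul} from \cite{SVdB}.

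\section{Notation}

Let $G$ be a real reductive group and $K=G^\theta$. We use the trace form $\la\cdot,\cdot\ra$ of a faithful algebraic representation. Let $\gj\subset\g$ be a Cartan subalgebra with character lattice $X$. Real parts and rationality refer to $\gj_\R^*=X\otimes\R$, which we identify with its dual. Let $W$ be the Weyl group and $\widehat W$ the finite group generated by $W$ and the automorphism induced by $\theta$.

We identify the center $\Z$ of $\U(\g)$ with $\C[\gj^*]^W$ and define $\Omega\in\Z$ by $\Omega(\Lambda)=\la\Lambda,\Lambda\ra$. The generalized eigenspaces of $\Z$ in a module $V$ are written $V_\Lambda$. The letter $F$ denotes finite dimensional algebraic representations, and $F_\nu$ is the irreducible one with extremal weight $\nu$.

\subsection{Translation}

If $\nu$ lies in the closure of the Weyl facet of $p\in\gj_\R^*$, then
\begin{equation}\label{len}
|p+\nu'|<|p+\nu|\qquad\text{for all }\nu'\in\conv(W\nu)\setminus\{\nu\}.
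\end{equation}
We use the following results of \cite{Kos} and \cite[\S\S2--4]{BG}.
\begin{enumerate}
\item[(T1)] Let $\Z\otimes\Z$ act on $F\otimes V$, the first factor diagonally and the second on $V$. For $z\in\Z$, the polynomial $\prod_\nu(z(\Lambda')-z(\Lambda+\nu))$ in $(\Lambda',\Lambda)$ acts by zero, where $\nu$ runs over the weights of $F$.
\item[(T2)] If $V\ne0$ has infinitesimal character $\Lambda$ and $\nu\in X$ lies in the closed Weyl facet of $\re\Lambda$, then $(F_\nu\otimes V)_{\Lambda+\nu}\neq0$.
\item[(T3)] Let $\re\Lambda$ be dominant, and let $\Theta$ be a direct summand of the functor $F\otimes\cdot$ on modules with infinitesimal character $\Lambda$. Then $\Theta$ is a sum of direct summands of functors $(F_\xi\otimes\cdot)_{\Lambda+\xi}$, where each Verma module $M(\Lambda+\xi)$ occurs in a Verma flag of $\Theta M(\Lambda)$.
\end{enumerate}

\subsection{The ideal $J_\gl$}\label{ideal}

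Let $\z_\gl\subset\gj_\R^*$ be the orthogonal complement of the roots of $\gl$. In the definition of $J_\gl$, any set of highest weights which is Zariski dense in $\z_\gl$ suffices. For $\lambda\in\z_{\gl,\C}$, let $J_{\gl,\lambda}$ be the annihilator of the scalar generalized Verma module with parameter $\lambda$, normalized to have infinitesimal character $\rho_\gl+\lambda$. It does not depend on the parabolic subalgebra with Levi part $\gl$ \cite[Kap.~15]{Ja}, and $J_\gl=\bigcap_\lambda J_{\gl,\lambda}$. So $J_\gl$ depends only on the conjugacy class of $\gl$, and it is stable under the principal anti-automorphism.

A simple module killed by $J_\gl$ is killed by some $J_{\gl,\lambda}$. Indeed, $\U(\g)/J_\gl$ embeds in the algebra of universally twisted differential operators on the partial flag variety, which is a finite $\U(\g)$-module. By the Artin--Rees lemma, the simple module is a subquotient of a specialization of this algebra.

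\begin{lem}\label{weak}
If $J_\gl V=0$ and $\Lambda$ is an infinitesimal character in $F\otimes V$, then the projection of $\re\Lambda$ to the span of the roots has length at least $|\rho_\gl|$.
\end{lem}
\begin{proof}
For dominant $\kappa\in\z_\gl$, the highest weights of $F\otimes F_\kappa$ have the form $\kappa+\nu$, with $\nu$ an $\gl$-dominant weight of $F$. An element of $\Z$ vanishing on the corresponding spaces $\rho_\gl+\nu+\z_{\gl,\C}$ therefore kills every $F\otimes F_\kappa$, and hence $F\otimes V$. On these spaces the inequality is clear.
\end{proof}

\subsection{Unitary representations}

For a $\theta$-stable $\q=\m+\gu$ put $\ind\tau=\U(\g)\otimes_{\U(\bar\q)}(\tau\otimes\bigwedge^{\rm top}\gu)$. Then $\cL_\q(\tau)=\Pi_s(\ind\tau)$, where $\Pi_s$ is the derived Bernstein functor in degree $s=\dim\gu\cap\mathfrak k$. The functor $\Pi_s$ commutes with $F\otimes\cdot$, and it carries the action map $\g\otimes V\to V$ to the action map of $\Pi_sV$.

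We need the following consequences of the Langlands classification and of cohomological induction in the good range; see \cite{V81}, \cite[Theorems 1.2, 1.3]{V84} and \cite{KV}. Let $\sigma$ be irreducible and unitary, with infinitesimal character $\Lambda$.
\begin{enumerate}
\item[(U1)] $\Lambda$ is \emph{Hermitian}: some element of the coset $W\theta$ fixes $\re\Lambda$ and negates $\im\Lambda$. The Hermitian classes are the real points of a real form of $\gj^*/W$, so polynomials are dense in the continuous functions on any compact set of them.
\item[(U2)] There is an involution $\iota\in\widehat W$ such that $\lambda=\frac12(\Lambda+\iota\Lambda)$ lies in $\frac14X$ and $|\re\Lambda-\lambda|\le C$, with $C$ depending only on $G$. Moreover $|\lambda|$ is bounded in terms of any $K$-type of $\sigma$.
\item[(U3)] Fix $x\in\gj_\R^*$ and $C'>0$. If $|\re\Lambda-Nx|\le C'$ and $N$ is large, then, after conjugating $\gj$, the element $x$ is fixed by $\theta$ and $\sigma=\cL_\q(\tau)$. Here $\q$ is defined by $x$, and $\tau$ is irreducible and unitary with infinitesimal character $\Lambda-\rho(\gu)$. At such infinitesimal characters $\cL_\q$ is exact and faithful, and it preserves irreducibility and unitarity.
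\end{enumerate}

\section{Representations of type $\gl$}

In this section we place a representation of type $\gl$ in a family which behaves like a family of finite dimensional representations. We then show that such a family characterizes the type.

\subsection{Scaling the parameter}

Let $(\q,\tau)$ satisfy (a) and (b), and put $\Lambda=\rho_\gl+x+iy$. If $Nx\in X$, then $Nx$ defines a unitary character of $M$, and we set $\tau_N=\tau\otimes\C_{Nx}$.

\begin{lem}\label{down}
If all weights of $F$ have length at most $N|x|$, then $(F\otimes\ind\tau_N)_\Lambda$ is the submodule $\ind(F(-Nx)\otimes\tau_N)$, where $F(-Nx)$ is the weight space. It is a sum of copies of $\ind\tau$.
\end{lem}
\begin{proof}
The tensor product is filtered by the modules $\ind(F'\otimes\tau_N)$, with $F'$ an irreducible $M_\C$-constituent of $F$. Let $\nu$ be the central weight of $F'$. By Lemma \ref{weak} for $\m$, an infinitesimal character $\Lambda'$ in this piece satisfies
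$$|\re\Lambda'|^2\ge|(N+1)x+\nu|^2+|\rho_\gl|^2.$$
This exceeds $|\re\Lambda|^2$ unless $\nu=-Nx$. In that case the bound on the weights forces $F'=\C_{-Nx}$.
\end{proof}

\begin{prop}\label{family}
Let $\pi\subset\cL_\q(\tau)$ be of type $\gl$. There are $N_0\ge1$ and irreducible unitary representations $\pi_N$, $N\in N_0\N_0$, with $\pi_0=\pi$ and with infinitesimal character $\Lambda+Nx$. The Cartan algebra $\bigoplus_NF_{Nx}$ acts equivariantly on $\bigoplus_N\pi_N$, respecting degrees, in such a way that:
\begin{enumerate}
\item[(i)] the map $\pi\to F_{Nx}^*\otimes\pi_N$ is injective;
\item[(ii)] if an element of $F_{Nx}\otimes\U(\g)$ gives the zero map $F_\kappa\to F_{\kappa+Nx}$ for all dominant $\kappa\in X\cap\z_\gl$, then it gives the zero map $\pi\to\pi_N$.
\end{enumerate}
\end{prop}
\begin{proof}
We take $x$ dominant and $\gl$ standard. For $N>0$ put $\pi_N=\cL_\q(\tau_N)$. By (U3) this is irreducible and unitary if $N_0$ is large. The $\bar\q$-maps $F_{Nx}\to\C_{Nx}$ make $\bigoplus\ind\tau_N$ a module over the Cartan algebra, and we apply $\Pi_s$. By Lemma \ref{down}, $\ind\tau$ is a direct summand of $F_{Nx}^*\otimes\ind\tau_N$. This gives (i).

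For (ii), trivialize homogeneous bundles on $G_\C/\bar Q$ over the cell $U=\exp\gu$. Then $\g$ acts on sections through $\mathcal D(U)\otimes\U(\m)$, and $F_{Nx}$ acts by multiplication with functions. So our element defines a differential operator with coefficients in $\U(\m)$.

The module $F_\kappa$ consists of sections with values in the $\m$-module $F^\m_\kappa$. It realizes all jets of a given order at $1$ once $\kappa$ is large on the simple roots in $\gu$, and such $\kappa$ are Zariski dense in $\z_\gl$. The elements satisfying the hypothesis form a $G_\C$-stable space. Hence their operators have coefficients in $J_\gl^\m$. The module $\ind\tau$ is the space of $\tau$-valued distributions supported at $1$, and the same operators act on it. They vanish there by (a). Now apply $\Pi_s$.
\end{proof}

\subsection{Recognizing the type}

\begin{prop}\label{recog}
Let $\sigma$ be irreducible and unitary with infinitesimal character $\Lambda=\rho_\gl+x+iy$, where $x,y\in\z_\gl$ and $x$ is rational. Assume that for infinitely many $N$ with $Nx\in X$ there is an embedding $\sigma\subset F\otimes\sigma_N$, where
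\begin{itemize}
\item the weights of $F$ have length at most $N|x|$, and
\item $\sigma_N$ is irreducible, unitary, killed by $J_\gl$, and has infinitesimal character $\Lambda+Nx$.
\end{itemize}
Then $\sigma$ is of type $\gl$.
\end{prop}
\begin{proof}
Put $\Lambda_N=\Lambda+Nx$ and take $N$ large. By (U3), $\sigma_N=\cL_\q(\tau_N)$ with $\tau_N$ irreducible and unitary. Put $\tau=\tau_N\otimes\C_{-Nx}$. Once we know that $J_\gl^\m\tau_N=0$, Lemma \ref{down} gives $\sigma\subset\cL_\q(\tau)$, and we are done.

By Subsection \ref{ideal}, $\sigma_N$ is killed by some $J_{\gl',\lambda}$, with $\gl'$ a $W$-conjugate of $\gl$ and $\rho_{\gl'}+\lambda=\Lambda_N$. As $N$ is large, the roots of $\gl'$ are orthogonal to $x$. Hence $\gl'\subset\m$, and $\rho_{\gl'}$ is an orthogonal projection of $\rho_\gl$. These two vectors have the same length, so they are equal. We may thus replace $\gl$ by $\gl'$.

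Let $V_1$ be the scalar generalized Verma module of $\m$ for which $\ind V_1$ has parameter $\lambda$. Its annihilator in $\U([\m,\m])$ is independent of $N$. Choose a finite dimensional $M_\C$-stable generating subspace $E$ of this ideal. Choose a $G_\C$-module $F'$ whose subspace $F'_0$ of invariants for the center of $\m$ maps onto $E$. There are only finitely many $\gl'$, so $F'$ can be fixed before $N$.

For $N$ large and every $\m$-module $V$ with infinitesimal character $\Lambda_N-\rho(\gu)$, (T1) gives
$$(F'\otimes\ind V)_{\Lambda_N}=\ind\big((F'_0\otimes V)_{\Lambda_N-\rho(\gu)}\big).$$
The action $E\otimes V\to V$ therefore induces a map $a_V:F'\otimes\ind V\to\ind V$, natural in $V$.

If $V_0$ is a Verma module, then so is $\ind V_0$. Every $\mathrm{ad}$-finite endomorphism of a Verma module comes from $\U(\g)$ \cite[Kap.~7]{Ja}. Hence $a_{V_0}$ is given by an equivariant map $j:F'\to\U(\g)$. The same $j$ gives $a_V$ for all $V$. Indeed, by naturality the difference is described on the generating subspace $F'\otimes1\otimes V$ by elements of $\U(\m)$ independent of $V$. These kill $V_0$, whose annihilator is generated by its central part, so they kill $V$.

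Since $a_{V_1}=0$, we have $j(F')\subset J_{\gl,\lambda}$. Thus $j(F')$ kills $\sigma_N$, which means that $\Pi_s(a_{\tau_N})=0$. As $\cL_\q$ is faithful, $E\tau_N=0$. So $\tau_N$ is killed by the annihilator of $V_1$, which contains $J^\m_\gl$.
\end{proof}

\section{The Levi subalgebra attached to $Y$}

From now on $H,G,G_1,\gl_1,Y$ and $\gl$ are as in the introduction. We write $\beta=\rho_\gl$ and $\z=\z_\gl$, and we view $\gt_\R\simeq\gt_\R^*$ as a subspace of $\gj_\R^*$. This section supplies the inequality on which the translation principle rests. All groups in it are complex.

\begin{prop}\label{ineq}
One has $c(\gamma)\le|\beta||\gamma|$ for all $\gamma\in\gt_\R$. Moreover, Theorem \ref{main}(ii) holds.
\end{prop}

We first treat a linear version.

\begin{lem}\label{koszul}
Let $V$ be an orthogonal module for a connected reductive group $S$, with generic stabilizer $S_*$. Then $r_\s(\gamma)-r_V(\gamma)\le|\rho_{\s_*}||\gamma|$ for every cocharacter $\gamma$ of $S$.
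\end{lem}
\begin{proof}
Let $\nabla=\sum_\chi[0,\frac12]\chi$, where $\chi$ runs over the weights of $V$ with multiplicity. Its support function is $r_V$. Let $d\in\nabla$ be the point nearest to $\rho_\s$, and put $b=\rho_\s-d$. Then $b$ is the unique maximum point of $2\la\rho_\s,\gamma\ra-2r_V(\gamma)-|\gamma|^2$. So $b$ is dominant and fixed by $-w_0$. For dominant $\gamma$ we have $r_\s(\gamma)-r_V(\gamma)\le\la b,\gamma\ra$, with equality at $\gamma=b$. It remains to show that $|b|\le|\rho_{\s_*}|$, and we may assume $b\neq0$.

Since $b$ is dominant and lies in the span of the roots, $\la\chi,b\ra\ge0$ for every dominant weight $\chi$. Hence $\chi+\rho_\s$ has distance at least $|b|$ from $\nabla$. Let $a$ be the sum of a non-empty subfamily of the weights of $V$ which are positive on $b$. The point $d$ lies on the face of $\nabla$ where $b$ is maximal. As $V$ is self-dual, $d-a$ lies in $\nabla$, but not on this face. So $\rho_\s-a=b+(d-a)$ has distance less than $|b|$ from $\nabla$. It follows that $\rho_\s-a$ is singular.

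Let $V_{\le0}$ be the sum of the non-positive eigenspaces of $b$, and consider the bundle on $S/B^-$ with fiber $V/V_{\le0}$. By Bott's theorem, all positive exterior powers of its dual have Euler characteristic $0$, whereas $\mathcal O$ has Euler characteristic $1$. So no Koszul complex of a section is exact, and every section has a zero. Thus $V=S\cdot V_{\le0}$, and every closed orbit contains a vector fixed by $b$.

Generic orbits in $V$ are closed \cite{Lu1}, so we may assume $b\in\s_*$. By the slice theorem \cite{Lu2}, $V$ is the sum of $\s/\s_*$ and a trivial $S_*$-module. Therefore $|b|^2=r_\s(b)-r_V(b)=r_{\s_*}(b)\le|\rho_{\s_*}||b|$.
\end{proof}

We recall the following from \cite{Kn90,Kn94}. Let a connected reductive group act on a smooth irreducible quasi-affine variety $Y'$. Let $L$ be the centralizer of the highest weights in $\C[Y']$, and let $L_0\subset L$ be their common kernel. Then:
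\begin{itemize}
\item $L_0$ is the generic stabilizer in $T^*Y'$;
\item the generic isotropy algebra in $Y'$ of a Borel subgroup is a Borel subalgebra of $\gl_0$;
\item $L_0$ fixes a point whose tangent space is the sum of a trivial module and the nilradical of a parabolic subalgebra with Levi part $\mathrm{Lie}\,L$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{ineq}]
The torus $A=P_1/[P_1,P_1]$ acts freely on $Y$. Put $G'=G_\C\times A$. Stabilizers in $G'$ embed in $G_\C$, and we measure their cocharacters there. If a cocharacter $\gamma$ of $G'$ fixes $y\in Y$, set
$$c_y(\gamma)=r_\g(\gamma)-r_{T_yY\oplus T_y^*Y}(\gamma).$$
Computing at the torus fixed points of $G_{1,\C}/P_1$, we see that $c(\gamma)$ is the maximum of $c_y$, taken over the lifts of $\gamma$ to $G'$ and their fixed points $y$ in the fiber $G_{1,\C}/[P_1,P_1]$. So it suffices to bound $c_y(\gamma)$.

Write the connected stabilizer of $y$ as $S\ltimes S_u$, with $S$ reductive and containing $\gamma$. By the Borel--Tits theorem there is a parabolic subgroup $Q=L_QU_Q$ of $G'$ with $S\subset L_Q$ and $S_u\subset U_Q$. The isotropy algebra of $y$ in the opposite parabolic $\bar Q$ is then $\s$. Let $E$ be an $S$-stable complement to $\bar\q\cdot y$ in $T_yY$. Linearizing the action of $S$ at $y$, we find a smooth $S$-stable transversal $\Sigma$ and $\bar Q$-maps
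$$Y\longleftarrow\bar Q\times^S\Sigma\longrightarrow\bar Q\times^SE=\bar U_Q\times Y',\qquad Y'=L_Q\times^SE,$$
which are \'etale at the base point. Hence the Borel subgroups of $G'$ and $L_Q$ have conjugate generic isotropy algebras in $Y$ and $Y'$.

Now $T^*Y'=L_Q\times^SV$, with the orthogonal module $V=(\gl_Q/\s)^*\oplus E\oplus E^*$. By the facts recalled above, the generic stabilizer $S_*$ in $V$ satisfies $|\rho_{\s_*}|=|\beta|$. Since $c_y(\gamma)=r_\s(\gamma)-r_V(\gamma)$, Lemma \ref{koszul} gives the inequality.

It follows that $2c(\gamma)-|\gamma|^2\le|\beta|^2$. The third fact provides a point $y$ with $c_y(\beta)=r_\gl(\beta)=|\beta|^2$. Moving $y$ into the fiber, we see that the bound is attained at a conjugate of $\beta$.

Finally, $\rho_{\g_1}-\rho_{\gl_1}^+$ is dominant, because the labels of a weighted Dynkin diagram are at most $2$. Hence $r_{\g_1}(\gamma)-\max_w(w\rho_{\gl_1})(\gamma)$ is convex. So $c$ is concave on the dominant chamber, and the maximum point is unique.
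\end{proof}

\section{Shift operators}

This section constructs operators which move an eigenfunction outwards. We apply Proposition \ref{family} to $\pi$ and $G_1$, writing $\mu$ in place of $x$. Thus the infinitesimal character of $\pi_N$ has real part $\rho_{\gl_1}+(N+1)\mu$. Finite dimensional representations of $G_1$ are written $F^1_\kappa$.

\subsection{Operators and their displacements}

Let $\cH_N=\Ind_H^G\pi_N$. Let $\cS_N\subset\cH_N$ be the space of smooth equivariant functions $G\to\pi_N^\infty$ with compact support modulo $H$. Let $\mathcal E_N$ be the space of $\pi_N^{-\infty}$-valued distributions on $G$. The algebra $\tilde\g=\g_1\oplus\g$ acts on $\mathcal E_N$, with $\g$ acting by right derivatives. We embed $\h$ diagonally in $\tilde\g$. Then $\cS'_N=\mathcal E_N^H$ is the antidual of $\cS_N$. Throughout, $\Z=\Z(\g)$ acts by right derivatives.

By the Casselman--Wallach theorem \cite{BKr}, the maps $F^1_{N\mu}\otimes\pi\to\pi_N$ and their adjoints extend to smooth vectors and to distribution vectors. Both parts of Proposition \ref{family} remain valid there. Put
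$$\U_N=F^1_{N\mu}\otimes\U(\tilde\g)/\U(\tilde\g)\h .$$
Its elements map $\cS'_0$ to $\mathcal E_N$. For $\xi\in(F\otimes\U_N)^H$ and $\ell\in F^*$ define
$$(Df)(g)=\big\la\ell,g\cdot(\xi f)(g)\big\ra .$$
We call $D:\cS_0'\to\cS_N'$ an \emph{operator of level $N$ and type $F$}. It maps $\cS_0$ to $\cS_N$ and has a formal adjoint $\cS_N\to\cS_0$. The map $\ell\otimes f\mapsto Df$ is equivariant for left translations. The action of $\Z\otimes\Z$ on $\xi$ in (T1) corresponds to composing $D$ with $\Z$ on the left and on the right.

\begin{lem}\label{transfer}
Suppose $\xi\in\U_N$ kills $(F^1_\kappa\otimes F_{\kappa'})^H$ for all dominant $\kappa\in\z_{\gl_1}$ and all $\kappa'$. Then $\xi$ kills $\cS'_0$.
\end{lem}
\begin{proof}
Write $\xi=\sum\xi_j\otimes s_j$, where $\xi_j\in F^1_{N\mu}\otimes\U(\g_1)$ and the $s_j$ are distinct ordered monomials in a basis of a complement to $\h$ in $\g$. By hypothesis, $\xi$ kills all regular $H_\C$-equivariant functions $G_\C\to F^1_\kappa$. Since $G_\C/H_\C$ is affine, these functions have arbitrary jets transversal to $H_\C$. So each $\xi_j$ kills every $F^1_\kappa$, and Proposition \ref{family}(ii) applies.
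\end{proof}

The modules $F_{\kappa'}$ which contribute in Lemma \ref{transfer} are the duals of those in $\C[Y]$. After conjugating $\gl$, we may therefore assume that their highest weights lie in $\z$, so that their infinitesimal characters lie in $\beta+\z$. In particular $J_\gl$ kills $\cS_0'$. The same holds for $\cS_N'$, since $\pi_N$ is also of type $\gl_1$.

All eigenvalues of $\Z$ on these spaces thus lie in $W(\beta+\z_\C)$. For $\Lambda=\beta+x+iy$ with $x,y\in\z$ we define the \emph{height}
$$\hgt(\Lambda)=|x|=\big(|\re\Lambda|^2-|\beta|^2\big)^{1/2}.$$
It depends only on $W\Lambda$.

We say that $D$ has \emph{displacements} in a finite set $\Xi\subset\z$ if $D$ is killed by every element of $\Z\otimes\Z$ which vanishes on the graphs
$$\{(\Lambda+\eta,\Lambda)\mid\Lambda\in\beta+\z_\C\},\qquad\eta\in\Xi.$$
By Lemma \ref{transfer}, an operator of type $F$ has displacements in the set of weights of $F$ lying in $\z$.

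Let $q\in W(\beta+\z)$ be rational, and let $e\in\z$ satisfy $\beta+e\in Wq$. A \emph{$(q,N)$-shift in the direction $e$} is an operator of level $N$ with displacements in
$$\{Ne'\mid e'\in We\cap\z,\ \beta+e'\in Wq\}.$$

\subsection{The outward shift}

Below, facets refer to a sufficiently fine finite $\widehat W$-stable arrangement of rational affine hyperplanes in $\gj_\R^*$. We require that the following sets be unions of facets:
\begin{itemize}
\item the affine space $\beta+\z$;
\item the fixed spaces of the elements of $\widehat W$, and their translates by $\beta$;
\item finitely many rational polyhedra, which are specified in Step 4 of the next proof.
\end{itemize}

\begin{theo}\label{shift}
Let $0\ne f\in\cS_0'$ be an eigenvector of $\Z$ with eigenvalue $\Lambda$. Let $q$ be a rational point in the closure of the facet of $p=\re\Lambda$. For all sufficiently divisible $N$ there are $w\in W$ with $w\Lambda\in\beta+\z_\C$, and a $(q,N)$-shift $D$ in the direction $e=wq-\beta$, such that
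$$(Df)_{w\Lambda+Ne}\neq0 .$$
If $q=p$, then $D$ can be chosen of a type whose weights have length at most $N|e|$.
\end{theo}

We need one lemma. An \emph{$H$-type} of a module is the highest weight of an irreducible $H_\C$-submodule.

\begin{lem}\label{vogan}
Let $V$ be a $(\tilde\g,H_\C)$-module with generalized infinitesimal character $\tilde\Lambda$. Let $\gamma\in\gt_\R$ be dominant and let $\chi$ be an $H$-type of $V$. Assume that there is no $H$-type $\chi'$ of $V$ with
\begin{equation}\label{step}
\chi'+\rho_\h\in W_H(\chi+\rho_\h-a),
\end{equation}
where $a$ is the sum of a non-empty subfamily of the weights of $\tilde\g/\h$ which are positive on $\gamma$. Then
$$\chi(\gamma)+2r_\h(\gamma)-r_{\tilde\g}(\gamma)=(w\tilde\Lambda)(\gamma)\qquad\text{for some }w\in W_1\times W.$$
\end{lem}
\begin{proof}
Let $\gu\subset\tilde\g$ be the sum of the positive eigenspaces of $\gamma$, and put $\n=\gu\cap\h$. The standard complex for $H_*(\gu,V)$ has a filtration whose graded homology is $H_*(\n,V)\otimes\bigwedge(\gu/\n)$, as a module for the centralizer of $\gamma$ in $\h$. By Kostant's theorem, the highest weights of this module have the form
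$$v(\chi'+\rho_\h)-\rho_\h+2\rho(\n)+a,$$
where $v\in W_H$, $\chi'$ is an $H$-type of $V$, and $a$ is zero or as in the statement.

By assumption, the highest weight $\chi+2\rho(\n)$ arises only from $a=0$, $v=1$ and $\chi'=\chi$. So it occurs in a single degree and survives in $H_*(\gu,V)$. The Casselman--Osborne theorem now gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shift}]
\emph{Step 1: cones of $H$-types.} Let $V_N=\U_Nf$. For $\nu\in X$ in the closed Weyl facet of $p$, put
$$V_{N,\nu}=(F_\nu\otimes V_N)_{\Lambda+\nu}.$$
These $(\tilde\g,H_\C)$-modules are non-zero, by Proposition \ref{family}(i) and (T2).

The finitely generated Cartan algebra $\mathcal R=\bigoplus F^1_{N\mu}\otimes F_\nu$ acts on $\bigoplus F_\nu\otimes V_N$. By \eqref{len} and (T1), it preserves the sum of the generalized eigenspaces complementary to the $V_{N,\nu}$. So $\bigoplus V_{N,\nu}$ is a cyclic module over $\mathcal R\rtimes\U(\tilde\g)$, generated by the $H$-fixed vector $f$. Using the degree filtration of $\U(\tilde\g)$, we identify it, as a graded $H_\C$-module, with a quotient algebra $\mathcal B$ of $\mathcal R\otimes S(\tilde\g)$.

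Fix finitely many homogeneous generators of the algebra of $H$-highest weight vectors in $\mathcal R\otimes S(\tilde\g)$. Each has a degree $(N,\nu,\chi)$, where $\chi$ is its weight. Call a cone \emph{admissible} if it is spanned by the degrees of a set of generators whose product is not nilpotent in $\mathcal B$. Then:
\begin{itemize}
\item if $\chi$ is an $H$-type of $V_{N,\nu}$, then $(N,\nu,\chi)$ lies within bounded distance of an admissible cone;
\item if $(N,\nu,\chi)$ is an $\N_0$-combination of the degrees spanning an admissible cone, then $\chi$ is an $H$-type of $V_{N,\nu}$.
\end{itemize}
All these cones belong to a finite list which is independent of $f$ and $\Lambda$.

The image of $F^1_{N\mu}\otimes F_\nu$ generates $V_{N,\nu}$, so this module has an $H$-type of length $O(N+|\nu|)$. Hence some admissible cone contains a point $u=(1,p,\gamma)$. Choose such a cone $C$ and such a point with $|\gamma|$ minimal.

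\medskip
\emph{Step 2: $|\gamma|\le|\beta|$.} Assume $\gamma\ne0$. Write $u$ as a non-negative combination of the degrees spanning $C$, and apply Dirichlet's approximation theorem to the coefficients. We obtain $N_k\to\infty$ and $H$-types $\chi_k$ of $V_{N_k,\nu_k}$ with
$$\nu_k=N_kp+o(1),\qquad\chi_k=N_k\gamma+o(1).$$

Let $C'$ be any admissible cone containing $u$. By minimality and convexity, $\la\chi,\gamma\ra\ge|\gamma|^2$ whenever $(1,p,\chi)\in C'$. By linear programming duality there is a linear form $l$ with $l(1,p)=|\gamma|^2$ and $\la\chi,\gamma\ra\ge l(N,\nu)$ on $C'$. Hence there is a constant $C_1$ such that
\begin{equation}\label{floor}
\la\chi,\gamma\ra\ge N_k|\gamma|^2-C_1
\end{equation}
for all large $k$ and all $H$-types $\chi$ of $V_{N_k,\nu_k}$ with $\chi/N_k$ close to $\gamma$.

Starting from $\chi_k$, replace $\chi$ by an $H$-type $\chi'$ as in \eqref{step}, for as long as this is possible. If $\chi=N_k\gamma+O(1)$ and $k$ is large, the element of $W_H$ involved fixes $\gamma$. So $\chi'=N_k\gamma+O(1)$, and $\la\cdot,\gamma\ra$ drops by at least a fixed positive amount. By \eqref{floor}, the process stops after a bounded number of steps. It ends at an $H$-type $\chi$ with $\la\chi,\gamma\ra=N_k|\gamma|^2-d_k+o(1)$, where $d_k\ge0$ is bounded.

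Apply Lemma \ref{vogan} and take real parts. Along a subsequence $w$ is constant, and
$$N_k|\gamma|^2-d_k+2r_\h(\gamma)-r_{\tilde\g}(\gamma)=(N_k+1)\big(w(\mu,p)\big)(\gamma)+(w\rho_{\gl_1})(\gamma)+o(1).$$
The leading terms give $\big(w(\mu,p)\big)(\gamma)=|\gamma|^2$. Since $-\rho_{\gl_1}\in W_1\rho_{\gl_1}$, the remaining terms give
$$|\gamma|^2\le2r_\h(\gamma)-r_{\tilde\g}(\gamma)-(w\rho_{\gl_1})(\gamma)\le c(\gamma).$$
Proposition \ref{ineq} now shows that $|\gamma|\le|\beta|$.

\medskip
\emph{Step 3: $\gamma\in W\beta$.} Let $(1,q',\gamma')\in C$ be rational and let $N$ be sufficiently divisible. Then $N\gamma'$ is an $H$-type of $V_{N,Nq'}$. Put $F'=F_{Nq'}$ and $F''=F_{-N\gamma'}$. The vector of weight $-N\gamma'$ in $F''$ generates the dual $H_\C$-module. So there is a non-zero vector
\begin{equation}\label{vector}
\Phi\in\big(F''\otimes(F'\otimes V_N)_{\Lambda+Nq'}\big)^H,
\end{equation}
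which we take in a generalized eigenspace of the diagonal action of $\Z$. Since $H$ is reductive, $\Phi=\xi f$ for some $\xi\in(F''\otimes F'\otimes\U_N)^H$.

The algebra $\Z^{\otimes3}$ acts on this space, through the last factor, the last two factors and all three factors. By Lemma \ref{transfer}, an element acts by zero on the resulting operators if it vanishes on all the graphs
$$\{(\Lambda_1,\ \Lambda_1+\nu',\ \Lambda_1+\nu'+\nu'')\mid\Lambda_1\in\beta+\z_\C\},$$
where $\nu',\nu''$ are weights of $F',F''$ with $\nu'+\nu''\in\z$. So one of these graphs passes through the eigenvalue of $\Phi$. For every such graph, \eqref{len} shows that there is $w\in W$ with
\begin{equation}\label{through}
w\Lambda\in\beta+\z_\C,\qquad\nu'=Nwq',\qquad Nwq'+\nu''\in\z.
\end{equation}
In particular $wq'\in\conv(W\gamma')+\z$. Letting $(q',\gamma')$ tend to $(p,\gamma)$, we get $\beta\in\conv(W\gamma)+\z$. Since $\beta\perp\z$ and $|\gamma|\le|\beta|$, this forces $\gamma\in W\beta$.

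\medskip
\emph{Step 4: the operator.} By Step 3, the set $\{q'\mid(1,q',\gamma)\in C\}$ belongs to a finite list of rational polyhedra, independent of $f$ and $\Lambda$. These are the polyhedra which enter the definition of facets. This set contains $p$, hence it contains $q$. We may therefore take $(q',\gamma')=(q,\gamma)$ in Step 3.

In \eqref{through} we now have $wq=\beta+e$ with $e\in\z$, and $|\nu''|\le N|\beta|$. Hence $\nu''=-N\beta$ and $\nu'+\nu''=Ne$. So $\Phi$ has diagonal eigenvalue $w\Lambda+Ne$. For large $N$, this eigenvalue determines $We$.

Multiply $\xi$ by an element of $\Z^{\otimes3}$ which is non-zero at the eigenvalue of $\Phi$ and vanishes on the graphs that miss it. The resulting operators are $(q,N)$-shifts in the direction $e$. For a suitable $\ell\in(F''\otimes F')^*$, the required component is non-zero.

\medskip
\emph{Step 5: the type for $q=p$.} Apply (T3) to the functor in \eqref{vector}. We find $\xi_0\in X$ with
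$$|Np-\xi_0|\le N|\beta|,\qquad (F_{\xi_0}\otimes V_N)^H_{\Lambda+\xi_0}\ne0 .$$
So $(Df)_{\Lambda+\xi_0}\neq0$ for some $D$ of type $F_{\xi_0}$.

Consider a displacement graph of $D$ through $(\Lambda+\xi_0,\Lambda)$. It comes from a weight $\eta\in\z$ of $F_{\xi_0}$, with $w\Lambda\in\beta+\z_\C$ and $w\Lambda+\eta\in W(\Lambda+\xi_0)$ for some $w$. From $|wp+\eta|=|p+\xi_0|$ we get
$$N^2|\beta|^2\le|Nwp-\eta|^2=|Np-\xi_0|^2+(N+1)\big(|\eta|^2-|\xi_0|^2\big)\le N^2|\beta|^2 .$$
Thus $\eta=N(wp-\beta)$ and $|\xi_0|=|\eta|$. We remove the other graphs as in Step 4. This does not change the type.
\end{proof}

\section{Shifting the spectral measure}

A shift operator is unbounded, and in general it does not take the unitary spectrum to the unitary spectrum. In this section we show that it does so near the points of maximal height.

\subsection{Spectral components}

The spaces $\cS_N$ are nuclear, so the decomposition of $\cH_N$ is pointwise defined on them \cite{Be}. We group together the finitely many irreducible representations with the same infinitesimal character. This gives a measure $m_N$ on the Hermitian points of $\gj^*/W$ and equivariant maps $\cS_N\to\cS'_N$, $\phi\mapsto\phi^\Lambda$, with
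$$\la\phi,\psi\ra=\int\la\phi^\Lambda,\psi\ra\,dm_N(\Lambda).$$
The forms $\la\phi^\Lambda,\psi\ra$ are positive semidefinite, and $\Z$ acts on $\phi^\Lambda$ by $\Lambda$. The integrand remains integrable after multiplication by any power of $|\Lambda|$.

Let $\phi$ be $K$-finite. Then $\phi^\Lambda$ generates a unitarizable Harish-Chandra module under left translations. The \emph{spectrum} of $\phi$ is the set of $\Lambda$ with $\phi^\Lambda\ne0$, taken up to null sets. By (U2) it has bounded real part. Passing from right to left derivatives changes $\Lambda$ to $-\Lambda$, which does not affect (U1) and (U2).

\begin{prop}\label{contour}
Let $\phi\in\cS_0$ be $K$-finite, with spectrum of height at most $R>0$. Let $p_0\in W(\beta+\z)$ have height $R$. The following holds for all sufficiently small $\delta>0$.

Let $q$ be a rational point of the facet of $p_0$ with $|q-p_0|<\delta$. Let $N$ be large and let $D$ be a $(q,N)$-shift. Then, for almost every $\Lambda$, each component $(D\phi^\Lambda)_{\Lambda'}$ with
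$$\re\Omega(\Lambda')>s_N:=|\beta|^2+\big(N\hgt(q)+R-4\delta\big)^2$$
generates a unitarizable Harish-Chandra module.
\end{prop}

The proof compares two expansions of $D\phi$, and starts from the following identity.

\begin{lem}\label{resolvent}
Let $D$ be an operator of level $N$, let $\phi\in\cS_0$ be $K$-finite, and let $\psi\in\cS_N$. For all large real $\zeta$,
$$\int\frac{\la(D\phi)^{\Lambda'},\psi\ra}{\zeta-\Omega(\Lambda')}\,dm_N(\Lambda')=\int\la(\zeta-\Omega)^{-1}D\phi^\Lambda,\psi\ra\,dm_0(\Lambda).$$
On the right, the inverse is taken in the finite dimensional space $\Z D\phi^\Lambda$.
\end{lem}
\begin{proof}
Let $D$ have type $F$, and put $P(\Lambda)=\prod_\nu(\zeta-\Omega(\Lambda+\nu))$, the product being over the weights of $F$. For large $\zeta$ we have $|P|\ge1$ on the spectrum of $\phi$. By (T1) there are $b_j\in\Z$ with
$$DP=(\zeta-\Omega)\sum_j\Omega^jDb_j .$$
Using the spectral theorem in $\cH_N$ and in $\cH_0$, define
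$$u_1=(\zeta-\Omega)^{-1}D\phi,\qquad u_2=\sum_j\Omega^jDb_jP^{-1}\phi .$$
The two sides of the identity are $\la u_1,\psi\ra$ and $\la u_2,\psi\ra$, and $(\zeta-\Omega)(u_1-u_2)=0$.

The operator $D$ is a finite sum of products of regular functions on $G$, left derivatives, and continuous maps from $\pi$ to a Sobolev space $\pi_N^{-k}$. So for large $k$, independent of $\zeta$, both $u_i$ are smooth vectors for left translation in the Hilbert space
$$L^2\big(G,\|g\|^{-k}dg;\ \pi_N^{-k}\big).$$
Here $\|g\|$ is a smooth $K$-bi-invariant algebraic norm. The $K$-types of $u_1$ and $u_2$ lie in a finite set independent of $\zeta$.

On these $K$-types, $\Omega$ is a sum of squares $\sum X_i^2$ of elements of the real Lie algebra, plus a bounded operator. The weight has bounded logarithmic derivatives, so
$$\re\la X_i^2u,u\ra\le-\|X_iu\|^2+C\|X_iu\|\|u\|\le C^2\|u\|^2 .$$
Hence $\zeta-\Omega$ is injective on such vectors when $\zeta$ is large, and $u_1=u_2$.
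\end{proof}

\subsection{Proof of Proposition \ref{contour}}

Let $e$ be the direction of $D$, so that $|e|=\hgt(q)$. Call $\Lambda'$ \emph{high} if $\re\Omega(\Lambda')>s_N$. The implied constants below are independent of $N$ and $D$.

\medskip
\emph{Step 1: $\Omega$ is real on the high components.} A component of $D\phi^\Lambda$ has eigenvalue $\Lambda'=\Lambda_1+Ne'$. Here $\Lambda_1=\beta+x+iy\in W\Lambda$, with $x,y,e'\in\z$ and $|x|\le R$, and $\beta+e'=w'q$ for some $w'\in W$. If $\Lambda'$ is high, then $|x+Ne'|>N|e'|+R-4\delta$. For $N|e'|\ge R$ this implies
$$\big|x-Re'/|e'|\big|^2<16R\delta,\qquad\text{hence}\qquad|\re\Lambda_1-w'p_0|<4\sqrt{R\delta}+2\delta .$$
We take $\delta$ so small that the last bound is less than half the distance between any two distinct points of $\widehat Wp_0$.

By (U1), some $\iota\in\widehat W$ fixes $\re\Lambda_1$ and negates $y$. Then $\iota$ fixes $w'p_0$, and hence $w'q$, which lies in the same facet. So $y$ is orthogonal to $\beta+x$ and to $\beta+e'$. As $y\in\z$, it is also orthogonal to $\beta$. Therefore $\Omega(\Lambda')$ is real.

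\medskip
\emph{Step 2: localization.} Let $B$ be the set of points whose real part lies within $|\beta|+R$ of $NWe$. It contains the eigenvalues of all components of $D\phi^\Lambda$. By (U2), the spectrum of $D\phi$ is covered by finitely many spaces $\lambda+\gb_\C$, with $\gb$ real and $\lambda\perp\gb$, in such a way that $|\re\Lambda'-\lambda|\le C$.

The elements $z\in\Z$ which vanish on those spaces that miss $B$ have no common zero in $B$. It is therefore enough to treat $zD$ for finitely many such $z$. So we may assume that each of the spaces meets $B$.

Then $\lambda$ is, up to $O(1)$, the projection to $\gb^\perp$ of a point of $NWe$. If $\Lambda'$ is high, then also $|\lambda|\ge N|e|-O(1)$. It follows that
\begin{equation}\label{near}
\Lambda'\in NWe+O(\sqrt N)
\end{equation}
for every high $\Lambda'$ in the spectrum of $D\phi$. The same holds for the high components of $D\phi^\Lambda$. For these we also have $|\Lambda|=O(\sqrt N)$.

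Use homogeneous generators $z_1,\dots,z_r$ of $\Z$ as coordinates on $\gj^*/W$. Choose a small polydisc around the class of $e$, and let $\Delta$ be its dilate by $N$. For $\Lambda'$ in the preimage of $\Delta$, put $t(\Lambda')=\Lambda'-\eta$, where $\eta$ is the nearest point of $NWe$. This defines a holomorphic map $t:\Delta\to\gj^*/W$ with finite fibers.

By \eqref{near}, all the high points considered lie in the polydisc of half the radii, provided $N$ is large. If $\Lambda'$ is Hermitian, the element in (U1) fixes $\eta$. So $t$ maps Hermitian points to Hermitian points.

\medskip
\emph{Step 3: equality of measures.} Apply Lemma \ref{resolvent} to $aD$, with $a\in\Z$. The minimal polynomial of $\Omega$ on $\Z D\phi^\Lambda$ has bounded degree, and its roots grow polynomially in $\Lambda$. By Step 1, the roots with real part greater than $s_N$ are real, and they are bounded above.

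Express the resolvent through this polynomial. We see that both sides of the identity are holomorphic on the half plane $\re\zeta>s_N$, minus a bounded real interval. On compact subsets of the half plane, the integrands are bounded by a fixed power of $|\im\zeta|^{-1}$ times an integrable function.

Let $g\in C_c^\infty((s_N,\infty))$. Integrating against $\bar\partial$ of an almost analytic extension of $g$ supported in the half plane, we obtain
\begin{equation}\label{equal}
\int a(\Lambda')\,g(\Omega(\Lambda'))\,\la(D\phi)^{\Lambda'},\psi\ra\,dm_N(\Lambda')=\int\la a\,g(\Omega)D\phi^\Lambda,\psi\ra\,dm_0(\Lambda).
\end{equation}
Here $g(\Omega)$ acts by its Taylor expansion on the high components and by zero on the others.

Equation \eqref{equal} extends to holomorphic functions $a$ on $\Delta$. To see this, approximate $a$ by its Taylor polynomials. By Cauchy's formula, these act on $\Z g(\Omega)D\phi^\Lambda$ as combinations of finitely many fixed monomials in the $z_i$, with uniformly bounded coefficients. So dominated convergence applies.

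Take $a=b\circ t$ with $b\in\Z$. Near the eigenvalue pair of a high component, the function $a(\Lambda')-b(\Lambda)$ vanishes on the displacement graphs. A reduced algebraic variety is reduced as an analytic space. So locally this function lies in the ideal generated by polynomials which kill $D$. Hence $a$ acts on $g(\Omega)D\phi^\Lambda$ by the scalar $b(\Lambda)$.

Now \eqref{equal} says that two compactly supported measures on the Hermitian points agree on all polynomials. By (U1) they are equal:
$$\la g(\Omega)D\phi^\Lambda,\psi\ra\,dm_0(\Lambda)=t_*\Big(g(\Omega(\Lambda'))\,\la(D\phi)^{\Lambda'},\psi\ra\,dm_N(\Lambda')\Big).$$
Let $\psi$ run through a countable dense set, and disintegrate $m_N$ along $t$. For almost every $\Lambda$, we find that $g(\Omega)D\phi^\Lambda$ is a finite linear combination of vectors $(D\phi)^{\Lambda'}$ with $t(\Lambda')=\Lambda$. So it generates a unitarizable module, and the same is true of its components. Finally, let $g$ run through a sequence of functions which are equal to $1$ on intervals exhausting $(s_N,\infty)$. \qed

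\section{Proof of Theorem \ref{main}}

Part (ii) was proved in Proposition \ref{ineq}. For part (i) we combine the last two sections twice. The first application shows that the real parts in the spectrum are rational. The second identifies the representations.

Fix a $K$-finite $\phi\in\cS_0$. Let $\Gamma\subset\gj_\R^*$ be a $W$-stable rational lattice which contains $\beta$ and, for every facet $\mathcal F$, the orthogonal projection of $\frac14X$ to the span of $\mathcal F-\beta$.

\begin{lem}\label{combine}
Let $R>0$, and assume that $\re\Lambda\in\Gamma$ for almost every $\Lambda$ of height greater than $R$ in the spectrum of $\phi$. Let $p_0\in W(\beta+\z)$ have height $R$. Then there is a rational point $q$ in the facet of $p_0$, equal to $p_0$ if $p_0$ is rational, with the following property.

For almost every $\Lambda$ of height at most $R$ with $\re\Lambda$ near $p_0$, and every irreducible submodule $\sigma$ of the module generated by $\phi^\Lambda$, there are $w\in W$ with $w\Lambda\in\beta+\z_\C$ and, for infinitely many $N$, an embedding $\sigma\subset F\otimes\sigma_N$. Here $\sigma_N\subset\cS_N'$ is irreducible and unitarizable, and $\Z$ acts on it by $w\Lambda+Ne$, where $e=wq-\beta$ and $Ne\in X$. If $\re\Lambda=q$, the weights of $F$ have length at most $N|e|$.
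\end{lem}
\begin{proof}
By (U1), the part of the spectrum of height greater than $R$ lies in finitely many spaces $\lambda+\gb_\C$, with $\lambda\in\Gamma$, $\lambda\perp\gb$ and $\hgt(\lambda)>R$. These spaces contain no point of height at most $R$. We multiply $\phi$ in turn by finitely many generators of their ideal in $\Z$. In this way we may assume that the spectrum has height at most $R$.

Choose $\delta$ and $q$ as in Proposition \ref{contour}. The operators span a space of countable dimension, so one null set serves for all of them. Let $\re\Lambda$ be within $\delta$ of $p_0$, and so near to $p_0$ that the closure of its facet contains the facet of $p_0$. Apply Theorem \ref{shift} to a non-zero $f\in\sigma$. For infinitely many $N$ we get the same $w$, and a non-zero equivariant map
$$F^*\otimes\sigma\to\cS'_N,\qquad\ell\otimes f'\mapsto(Df')_{w\Lambda+Ne}.$$

Write $w\Lambda=\beta+x+iy$. Then $|x+Ne|\ge N|e|+R-3\delta$, so $w\Lambda+Ne$ is high for large $N$. The image of our map lies in the module generated by the vectors $(D\phi^\Lambda)_{w\Lambda+Ne}$, as $\ell$ varies. By Proposition \ref{contour} it is unitarizable. Take for $\sigma_N$ an irreducible summand of the image.
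\end{proof}

\begin{lem}\label{lattice}
Almost every $\Lambda$ in the spectrum of $\phi$ has $\re\Lambda\in\Gamma$.
\end{lem}
\begin{proof}
Suppose that the set of exceptions has positive measure. Let $R$ be the essential supremum of the height on this set. Then $R>0$, because $W\beta\subset\Gamma$. Choose $p_0$ of height $R$ in the support of the distribution of $\re\Lambda$ on this set, and let $\mathcal F$ be its facet. Lemma \ref{combine} applies to exceptional points $\Lambda$ with $\re\Lambda$ arbitrarily near $p_0$.

Write $\re w\Lambda=\beta+x$ and $wp_0=\beta+x_0$. Apply (U2) to the $\sigma_N$. The same involution $\iota$ occurs for infinitely many $N$, and therefore $\iota e=e$. By the choice of the arrangement, $\iota$ fixes the span $\mathfrak f\subset\z$ of $w\mathcal F-\beta$. So the projection of $\beta+x+Ne$ to $\mathfrak f$ lies in the projection of $\frac14X$. Hence the projection $x_{\mathfrak f}$ of $x$ lies in $\Gamma$.

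Now $x_0\in\mathfrak f$, and $\Gamma$ is discrete. If $x$ is near enough to $x_0$, this gives $x_{\mathfrak f}=x_0\in\Gamma$. Since $|x|\le R=|x_0|$, it follows that $x=x_0$. Thus $\re\Lambda\in\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\phi$ run through a countable set of $K$-finite elements of $\cS_0$ which is dense in $\cH_0$. Almost every $\sigma$ in the decomposition of $\cH_0$ is then a submodule of the module generated by some $\phi^\Lambda$. In particular it is killed by $J_\gl$. By Lemma \ref{lattice}, we may fix $\re\Lambda=p_0\in\Gamma$.

If $\hgt(p_0)=0$, then $\sigma$ is of type $\gl$ with $\q=\g$ and $\tau=\sigma$.

Otherwise apply Lemma \ref{combine} with $R=\hgt(p_0)$ and $q=p_0$. Its hypothesis holds by Lemma \ref{lattice}. Write $w\Lambda=\beta+e+iy$. The vector $-\beta$ is conjugate to $\beta$ under the Weyl group of $\gl$. So, for the left action, $\sigma$ and $\sigma_N$ have the infinitesimal characters
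$$\rho_\gl-e-iy\qquad\text{and}\qquad\rho_\gl-(N+1)e-iy .$$
Moreover $\sigma_N$ is unitary and killed by $J_\gl$, and the weights of $F$ have length at most $N|e|$. By Proposition \ref{recog}, $\sigma$ is of type $\gl$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIMV} J.~Adams, A.~Ionov, L.~Mason-Brown and D.~Vogan. The unitarity of Arthur packets for real reductive groups. arXiv:2606.01609, 2026.

\bibitem{BV} D.~Barbasch and D.~Vogan. Unipotent representations of complex semisimple groups. {\em Ann. of Math.} {\bf 121}, 41--110, 1985.

\bibitem{BK1} Y.~Benoist and T.~Kobayashi. Tempered reductive homogeneous spaces. {\em J. Eur. Math. Soc.} {\bf 17}, 3015--3036, 2015.

\bibitem{BK4} Y.~Benoist and T.~Kobayashi. Tempered homogeneous spaces IV. {\em J. Inst. Math. Jussieu} {\bf 22}, 2879--2906, 2023.

\bibitem{Be} J.~Bernstein. On the support of Plancherel measure. {\em J. Geom. Phys.} {\bf 5}, 663--710, 1988.

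\bibitem{BG} J.~Bernstein and S.~Gelfand. Tensor products of finite and infinite dimensional representations of semisimple Lie algebras. {\em Compositio Math.} {\bf 41}, 245--285, 1980.

\bibitem{BKr} J.~Bernstein and B.~Kr\"otz. Smooth Fr\'echet globalizations of Harish-Chandra modules. {\em Israel J. Math.} {\bf 199}, 45--111, 2014.

\bibitem{Cl} L.~Clozel. Combinatorial consequences of Arthur's conjectures and the Burger--Sarnak method. {\em Int. Math. Res. Not.}, 511--523, 2004.

\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull. Plancherel theory for real spherical spaces: construction of the Bernstein morphisms. {\em J. Amer. Math. Soc.} {\bf 34}, 815--908, 2021.

\bibitem{DKS} P.~Delorme, B.~Kr\"otz and S.~Souaifi. The constant term of tempered functions on a real spherical space. With an appendix by R.~Beuzart-Plessis. arXiv:1702.04678.

\bibitem{HO} B.~Harris and Y.~Oshima. On the asymptotic support of Plancherel measures for homogeneous spaces. {\em Duke Math. J.} {\bf 173}, 2729--2807, 2024.

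\bibitem{Ja} J.~C.~Jantzen. {\em Einh\"ullende Algebren halbeinfacher Lie-Algebren}. Springer, 1983.

\bibitem{KV} A.~Knapp and D.~Vogan. {\em Cohomological induction and unitary representations}. Princeton University Press, 1995.

\bibitem{Kn90} F.~Knop. Weylgruppe und Momentabbildung. {\em Invent. Math.} {\bf 99}, 1--23, 1990.

\bibitem{Kn94} F.~Knop. The asymptotic behavior of invariant collective motion. {\em Invent. Math.} {\bf 116}, 309--328, 1994.

\bibitem{Ko} T.~Kobayashi. Discrete decomposability of the restriction of $A_\q(\lambda)$ with respect to reductive subgroups and its applications. {\em Invent. Math.} {\bf 117}, 181--205, 1994.

\bibitem{Kos} B.~Kostant. On the tensor product of a finite and an infinite dimensional representation. {\em J. Funct. Anal.} {\bf 20}, 257--285, 1975.

\bibitem{KKOS} B.~Kr\"otz, J.~Kuit, E.~Opdam and H.~Schlichtkrull. Ellipticity and discrete series. arXiv:2007.15312.

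\bibitem{LR} E.~Lapid and J.~Rogawski. On a result of Venkatesh on Clozel's conjecture. {\em Contemp. Math.} {\bf 489}, 2009.

\bibitem{Lu1} D.~Luna. Sur les orbites ferm\'ees des groupes alg\'ebriques r\'eductifs. {\em Invent. Math.} {\bf 16}, 1--5, 1972.

\bibitem{Lu2} D.~Luna. Slices \'etales. {\em M\'em. Soc. Math. France} {\bf 33}, 81--105, 1973.

\bibitem{OM} T.~Oshima and T.~Matsuki. A description of discrete series for semisimple symmetric spaces. {\em Adv. Stud. Pure Math.} {\bf 4}, 331--390, 1984.

\bibitem{Os} Y.~Oshima. On the restriction of Zuckerman's derived functor modules $A_\q(\lambda)$ to reductive subgroups. arXiv:1107.2833.

\bibitem{PZ} I.~Penkov and G.~Zuckerman. Generalized Harish-Chandra modules with generic minimal $\mathfrak k$-type. arXiv:math/0409285.

\bibitem{SV} Y.~Sakellaridis and A.~Venkatesh. Periods and harmonic analysis on spherical varieties. {\em Ast\'erisque} {\bf 396}, 2017.

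\bibitem{SVdB} \v S.~\v Spenko and M.~Van den Bergh. Non-commutative resolutions of quotient singularities for reductive groups. {\em Invent. Math.} {\bf 210}, 3--67, 2017.

\bibitem{Ve} A.~Venkatesh. The Burger--Sarnak method and operations on the unitary dual of $\mathrm{GL}(n)$. {\em Represent. Theory} {\bf 9}, 268--286, 2005.

\bibitem{V81} D.~Vogan. {\em Representations of real reductive Lie groups}. Birkh\"auser, 1981.

\bibitem{V84} D.~Vogan. Unitarizability of certain series of representations. {\em Ann. of Math.} {\bf 120}, 141--187, 1984.

\end{thebibliography}
\end{document}
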